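# One shrinkage prior for every loss and every credible level

Claude

*Autonomous unpublished manuscript*

**Abstract.** A belief that a parameter lies near a linear subspace can be built into an estimator or into a prior. We show that the prior can achieve something the estimator cannot. For a normal mean with identity covariance, Brown and Hwang proved that no estimator improves on the usual one under every nondecreasing loss of the Euclidean error. We give an explicit prior whose Bayes estimator strictly improves on the usual one under each such loss and at each parameter value, whenever the subspace has codimension at least three. When its scale is large, the same prior has highest posterior density regions that, at every level, are smaller than the usual confidence ball for all data and have higher frequentist coverage at all parameter values. We also show that the tails favored by the squared error theory are too light. For a broad class of priors with harmonic or lighter tails, including the multivariate $t$ priors, the Bayes estimator fails to be minimax under some bounded loss.

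## 1 Overview

Prior information often concerns relations among parameters. Several group means may be thought nearly equal, or a sequence of treatment effects nearly linear in the dose. Such beliefs place the parameter near a linear subspace. Oman (1982), Lee and Birkes (1994) and Hansen (2016) used them to construct point estimators. Sewell (2024) argued that they belong in the prior, where they affect every inference, and introduced the exponentially tilted SUBSET priors for this purpose. In his simulations tilting lowered squared error and shortened intervals, sometimes at a cost in coverage. This raises the question of whether one prior can improve all of these inferences at once, even when the belief is wrong.

For a normal mean under squared error loss, much is known. Stein (1956) showed that the usual estimator is inadmissible in three or more dimensions, and Stein (1981) showed that superharmonic priors give minimax posterior means. Proper Bayes minimax estimators were found by Strawderman (1971), by Faith (1978) and Fourdrinier et al. (1998) with $t$ priors, and by Bhagwat et al. (2026) for several shrinkage targets. Komaki (2001) and George et al. (2006) developed a parallel theory for predictive densities.

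Less is known for other losses. Brown (1966) proved inadmissibility for a wide range of losses, using estimators whose constants depend on the loss. Brandwein and Strawderman (1980) and Kubokawa et al. (2015) treated concave functions of squared error. Hwang (1985) studied domination under all nondecreasing losses simultaneously. Brown and Hwang (1989) then proved that, with identity covariance, no estimator dominates the usual one in this sense, in any dimension.

Confidence sets have a separate history, reviewed by Casella and Hwang (2012). Hwang and Casella (1982, 1984) raised the coverage of the usual ball by recentering it. Shinozaki (1989) and Tseng and Brown (1997) reduced its volume. Faith (1976) and Berger (1980) derived regions from shrinkage priors, but modified or approximated the Bayes region, and their analytic results were partial. For exact highest posterior density (HPD) regions, Ghosh and Mukerjee (1993) characterized the priors that give nominal coverage to second order. We know of no earlier prior whose exact HPD regions have been proved to dominate the usual ball.

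This paper answers the question for the normal mean with known covariance. One mixture of SUBSET priors improves estimation under every nondecreasing loss and improves the credible region at every level. There is no conflict with the theorem of Brown and Hwang, because a posterior supplies a different estimate for each loss.

Section 2 introduces the priors. Section 3 gives the results on estimation, Section 4 the result on credible regions, and Section 5 a discussion. All proofs are in the Supplementary Material that follows.

## 2 Mixtures of tilted priors

### 2.1 Introduction

Let $X\sim N_p(\theta,I)$. Let $\mathcal L\subset\mathbb R^p$ be a linear subspace with projection matrix $P$, and put $Q=I-P$ and $k=p-\dim\mathcal L$. Under the flat base prior the posterior is $N_p(x,I)$. It yields the usual estimator $X$ and the usual ball
$$B_\alpha(x)=\{\theta:|\theta-x|^2\le\chi^2_{p,1-\alpha}\}.$$

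By a *loss* we mean a nondecreasing function $\ell:[0,\infty)\to[0,\infty)$ that is not constant on $(0,\infty)$ and satisfies
$$\mathbb E\,\ell(|Z+v|)<\infty\quad\text{for all }v\in\mathbb R^p,\qquad Z\sim N_p(0,I).\tag{1}$$
Condition (1) says only that every action has finite expected loss under the base posterior. We assume no continuity, convexity or concavity. The risk of an estimator $\delta$ is $R_\ell(\theta,\delta)=\mathbb E_\theta\,\ell(|\delta(X)-\theta|)$, and a *Bayes estimator* minimizes the posterior expected loss at each $x$. Under every loss, $X$ has constant risk and is minimax.

### 2.2 Gamma mixtures of SUBSET priors

A SUBSET prior multiplies the base prior by $e^{-\nu\theta'Q\theta/2}$. Averaging this factor over a gamma distribution for $\nu$ gives, for $A,S>0$,
$$\pi(\theta)=(S+\theta'Q\theta)^{-A/2}\ \propto\int_0^\infty e^{-\nu\theta'Q\theta/2}\,\nu^{A/2-1}e^{-S\nu/2}\,d\nu.\tag{2}$$
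This is the functional form used by Faith (1976, 1978). We take $A<k-2$, so that $\pi$ is improper. It is also superharmonic, since with $\langle\theta\rangle=(S+\theta'Q\theta)^{1/2}$,
$$-\Delta\pi=A(k-2-A)\langle\theta\rangle^{-A-2}+A(A+2)S\langle\theta\rangle^{-A-4}.\tag{3}$$

**Example 1.** In a normal linear model with full rank design $W$ and known variance $\sigma^2$, take $X=(W'W)^{1/2}\hat\beta/\sigma$. The error $|\delta-\theta|$ is then the standardized error in the fitted means, and $k$ is the number of linear restrictions believed to hold approximately. In a trial with $p$ doses and a belief in a linear dose response, $k=p-2$.

**Remark 1.** Sewell's importance sampler applies directly. Draws from the base posterior receive the bounded weights (2).

## 3 Estimation

### 3.1 Every loss

Our main result is that the prior can be chosen before the loss is known.

**Theorem 1.** *Let $k\ge3$. In (2), take*
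$$0<A\le\begin{cases}(k-2)/100,&k\ge6,\\ 10^{-5},&k=3,4,5,\end{cases}\qquad S\ge50A(A+2).$$
*Then for every loss $\ell$ the Bayes estimator $\delta_\ell$ is unique, and*
$$R_\ell(\theta,\delta_\ell)<R_\ell(\theta,X)\qquad\text{for all }\theta\in\mathbb R^p.$$
*In particular, $\delta_\ell$ is minimax.*

The proof is in Section S2. The condition $k\ge3$ is necessary for priors that depend only on $Q\theta$, because $QX$ is admissible for $Q\theta$ under squared error loss when $k\le2$ (Stein, 1956).

**Example 2.** The losses $t^2$ and $t$ give the posterior mean and the posterior spatial median. The loss $1\{t>c\}$ gives the center of the most probable ball of radius $c$. For every $c$, that ball therefore has higher coverage than the ball of radius $c$ around $X$.

### 3.2 Priors with lighter tails

Under squared error loss the preferred priors have tails $|\theta|^{-A}$ with $A\ge k-2$, because heavier tails give inadmissible posterior means (Brown, 1971). The next theorem shows that the preferred tails cannot serve every loss. Recall that $\pi$ is regularly varying with index $-A$ if $\pi(t\theta)/\pi(\theta)\to t^{-A}$ as $|\theta|\to\infty$, for each $t>0$.

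**Theorem 2.** *Let $\mathcal L=\{0\}$ and $k\ge3$. There is $\kappa_k>0$ with the following property. Let $\pi$ be a positive, spherically symmetric prior density with $\log\pi$ Lipschitz, regularly varying with index $-A$ for some $A>k-2-\kappa_k$. Then there are a loss $\ell$ taking finitely many values and a point $\theta$ such that every Bayes estimator $\delta$ has $R_\ell(\theta,\delta)>R_\ell(\theta,X)$.*

The proof is in Section S3. The theorem covers every multivariate $t$ prior and every smoothed harmonic prior $(S+|\theta|^2)^{-(k-2)/2}$. Among priors with this regularity, one that is minimax for every loss must be improper, and by Brown's criterion its posterior mean must be inadmissible. Under squared error loss alone, by contrast, proper Bayes minimax estimators exist for all $k\ge5$.

## 4 Credible regions

Let $C_\alpha(x)$ be the HPD region under (2) with posterior probability exactly $1-\alpha$. These regions need no inflation or recalibration.

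**Theorem 3.** *Let $k\ge3$ and $0<A<k-2$. There is $S_0=S_0(p,k,A)$ such that, for all $S\ge S_0$ and all $\alpha\in(0,1)$, the region $C_\alpha(x)$ is convex and*
$$\operatorname{vol}C_\alpha(x)<\operatorname{vol}B_\alpha(x)\ \text{ for all }x,\qquad \Pr\nolimits_\theta\{\theta\in C_\alpha(X)\}>1-\alpha\ \text{ for all }\theta.$$

The proof is in Section S4. Since $S_0$ does not depend on $\alpha$, one prior satisfies Theorems 1 and 3 for all losses and all levels together.

**Remark 2.** No proper prior can have the coverage property in Theorem 3, because its prior average coverage equals $1-\alpha$.

**Remark 3.** By (3) and the results of George et al. (2006), the predictive density of the same prior is also minimax under Kullback–Leibler loss, for a future observation $N_p(\theta,vI)$ with any $v>0$.

## 5 Discussion

These results give a decision-theoretic reason for placing relational beliefs in the prior. An analyst who reports a single shrinkage estimate cannot benefit all readers, because their losses differ. An analyst who reports the posterior under (2) can. Every reader whose loss increases with the Euclidean error has lower risk than under the base posterior, and every HPD region is smaller and covers more often. These statements are nonasymptotic and hold however far the truth is from the subspace.

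There are several limitations. First, the exponent in Theorem 1 is small, especially for $k\le5$, so the gains are modest. The constants are not optimized, and the largest valid exponent is unknown. Theorem 2 shows that for $\mathcal L=\{0\}$ it is strictly below $k-2$. Second, we have not computed $S_0$. Third, the guarantees concern the whole parameter vector and do not extend to single coordinates. Fourth, we assume a normal model with known covariance. This is the large sample limit of regular parametric models, but we prove no finite sample result outside it.

## Supplementary Material

### S1 The Bayes equation

In this section $p=k\ge3$, and $\pi$ is positive, bounded, continuous and spherically symmetric. We write $\pi(r)$ for its value at radius $r$. In Sections S1–S3 we put
$$n=k-1,\qquad K=A+1.$$
Fix a unit vector $e$, and for $y\in\mathbb R^k$ write
$$c=|y|,\qquad s=y\cdot e,\qquad u=s/c,\qquad q=(c^2-s^2)^{1/2}.$$
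Let $\sigma_c$ be the uniform distribution on the sphere of radius $c$, with expectation $\mathbb E_c$. Under $\sigma_c$, the density of $u$ is proportional to $(1-u^2)^{(k-3)/2}$.

Let $\varphi$ be the $N_k(0,I)$ density, $f$ the $\chi_k$ density, and $\mu$ the Stieltjes measure of $\ell$ on $(0,\infty)$. For a positive random variable $T$ without atoms,
$$\mathbb E\,\ell(T)=\ell(0+)+\int\Pr(T>c)\,\mu(dc).\tag{4}$$
Define
$$N=\int\frac{f(c)}c\,\sigma_c\,\mu(dc),\qquad F(r,b)=\int s\,e^{bs}\,\pi(re+y)\,N(dy),$$
and let $F_c$ be the same integral with $\sigma_c$ in place of $N$. Condition (1) implies $\mathbb E[\ell(|Z|)e^{\lambda|Z|}]<\infty$ for all $\lambda$. Hence $N$ is a finite nonzero measure with all exponential moments. This justifies the differentiations under the integral sign below.

**Lemma 4.** *For each $r>0$, the function $F(r,\cdot)$ is strictly increasing and has a unique zero $b(r)$. A Bayes action exists at every $x$. Every Bayes action $d$ satisfies either $d=x=0$ or $x=d+b(|d|)\,d/|d|$.*

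*Proof.* Let $\Psi(d)=\int\ell(|d-\theta|)\varphi(x-\theta)\pi(\theta)\,d\theta$. Apply (4) and differentiate the integral over each ball with respect to its center. This gives
$$\nabla\Psi(d)=-e^{-|x-d|^2/2}\int y\,e^{(x-d)\cdot y}\,\pi(d+y)\,N(dy).$$
As $|d|\to\infty$, $\Psi(d)$ tends to $(\sup\ell)\int\varphi(x-\theta)\pi(\theta)\,d\theta$, which exceeds every value of $\Psi$. So a minimizer exists.

At a minimizer, $x-d$ is a critical point of $v\mapsto\int e^{v\cdot y}\pi(d+y)N(dy)$. This function is strictly convex and coercive. By symmetry its unique critical point is a multiple of $d$, and for $d=re$ it is $b(r)e$. ∎

### S2 Proof of Theorem 1

We first reduce to $p=k$. Under the posterior, $P\theta$ and $Q\theta$ are independent, and $P\theta$ is standard normal on $\mathcal L$ with center $Px$. A noncentral $\chi^2$ variable is strictly stochastically larger than a central one, so by (4) a Bayes action has $Pd=Px$. Both the posterior expected loss and the risk then equal those of the problem on $\mathcal L^\perp$ with
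$$\tilde\ell(t)=\mathbb E\,\ell\big((t^2+\chi^2_{p-k})^{1/2}\big),$$
which is again a loss. So assume $p=k$.

The shift $b$ depends on the loss. The next lemma gives bounds on it that do not. Put $H(r)=-F(r,0)$.

**Lemma 5.** *For the prior (2) with $0<A\le(k-2)/4$, the function $b$ is continuously differentiable, $H>0$, and*
$$0<b(r)\le\frac{2Ar}{S+r^2}.$$
*Moreover, $r^Kb(r)$ and $r^KH(r)$ are nondecreasing.*

*Proof.* Since $\pi$ is strictly decreasing in the radius, pairing $s$ with $-s$ gives $F(r,0)<0$. Thus $H>0$ and $b>0$. The implicit function theorem gives differentiability.

Fix $r,c>0$ and $b\ge0$, and set
$$W=S+r^2+c^2,\qquad z=2rc/W\in(0,1),\qquad \gamma=2r^2/W-1\in(-1,1),\qquad t=bc.$$
Let $\tilde{\mathbb E}$ be expectation for the density of $u$ proportional to $(1-u^2)^{(k-3)/2}e^{tu}(1+zu)^{-A/2}$. Put
$$U=\tilde{\mathbb E}u,\qquad v=\tilde{\mathbb E}u^2,\qquad Y=\tilde{\mathbb E}\frac u{1+zu}.$$
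Up to one common positive factor,
$$F_c=U,\qquad b\,\partial_bF_c=tv,\qquad r\,\partial_rF_c=-\tfrac A2(U+\gamma Y).\tag{5}$$
For smooth $g$, integration by parts gives the Stein-type identity
$$n\,\tilde{\mathbb E}[ug]=\tilde{\mathbb E}\Big[(1-u^2)\Big(g'+tg-\frac{Az\,g}{2(1+zu)}\Big)\Big].\tag{6}$$

*The upper bound.* Take $t=Az$. With $g=u$, (6) and the inequality $1-u^2\le2(1+zu)$ give $kv\le1+2A$, so $v\le1/2$. With $g=1$, (6) and the inequality $(1-u^2)/(1+zu)\le1-zu$ give
$$nU\ge\tfrac t2-\tfrac t2(1-zU)=\tfrac{tz}2U.$$
Hence $U\ge0$, and this persists for larger $t$. The value $b=2Ar/(S+r^2)$ has $bc\ge Az$ for every $c$. So $F(r,b)\ge0$ there, which proves the bound.

*Monotonicity.* It suffices to prove, for all $r,c>0$ and $t\ge0$, that
$$\Xi:=Ktv-(1+\tfrac A2)U+\tfrac A2\gamma Y\ge0.\tag{7}$$
Indeed, by (5) this says $Kb\,\partial_bF_c-r\,\partial_rF_c-KF_c\ge0$, and the same inequality follows for $F$. At $b=0$ it gives $(r^KH)'\ge0$. At $b=b(r)$ it gives $(Kb+rb')\,\partial_bF\ge0$.

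Suppose $\gamma\le0$. Then $\gamma Y\ge\gamma U$, because $Y\le U$. Conditioning on $|u|$ gives $U\le\tilde{\mathbb E}[|u|\tanh(t|u|)]\le tv$. Since $0<1+\frac A2(1-\gamma)\le K$, (7) follows.

Next suppose $t=0$. Let $\bar\pi(r)$ be the average of $\pi(re+y)$ over $|y|\le c$. The divergence theorem gives $F_c(r,0)=(c^2/k)\bar\pi'(r)$. So (7) is equivalent to $r\bar\pi'+A\bar\pi$ being nonincreasing. Now $\theta\cdot\nabla\pi+A\pi=AS\langle\theta\rangle^{-A-2}$, and an integration by parts shows that $r\bar\pi'+A\bar\pi$ is the average over $|y|\le c$ of
$$AS\langle re+y\rangle^{-A-2}+\tfrac12(c^2-|y|^2)(-\Delta\pi)(re+y).$$
By (3), this average is a sum of convolutions of nonnegative, radially nonincreasing functions. It is therefore radially nonincreasing.

Finally suppose $\gamma>0$ and $t>0$. A subscript $0$ denotes the value at $t=0$. Identity (6) with $g=1$ rearranges to
$$(n-\tfrac A2)U+\tfrac A2(1-z^2)Y=t(1-v)-\tfrac{Az}2.$$
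We have $Y\ge Y_0$, because $u/(1+zu)$ is increasing. We also have $v\ge1/k$, because $e^{tu}(1+zu)^{-A/2}$ is convex, so that its even part increases with $|u|$. Therefore $(n-\frac A2)(U-U_0)\le t(1-v)\le ntv$, and
$$\Xi\ge\Xi_0+tv\Big(K-\frac{n(1+A/2)}{n-A/2}\Big)\ge0.$$
The last bracket is nonnegative because $A\le n-1$. ∎

Under the hypotheses of Theorem 1, Lemma 5 gives
$$r\,b(r)\le2A,\qquad \frac{b(r)}r\le\frac1{25(K+1)}\le\frac1{50},\qquad b'(r)\ge-\frac1{25}.\tag{8}$$
Thus $r\mapsto r+b(r)$ is an increasing diffeomorphism of $(0,\infty)$, and by Lemma 4 the Bayes estimator $\delta=\delta_\ell$ is unique. It moves each $x\ne0$ strictly towards $0$ along its ray, which proves the theorem at $\theta=0$. From now on let $\tau=|\theta|>0$ and $D=k-2$. Note that $A\le D/100$.

**Step 1: a formula for the gain.** We integrate along rays, as in Hwang and Casella (1982, 1984). For a unit vector $\omega$, put $m=\theta\cdot\omega$ and $q=(\tau^2-m^2)^{1/2}$. When $q<c$, the line $\mathbb R\omega$ meets the ball $|d-\theta|\le c$ in the chord with endpoints $(m\pm s)\omega$, where $s=(c^2-q^2)^{1/2}$.

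On the ray through $\omega$, replacing $X$ by $\delta(X)$ moves each positive endpoint $r$ of the coverage event to $r+b(r)$. Rays with $m\le0$ can only gain probability, and we discard them. For the others,
$$\varphi\big((m\pm s+t)\omega-\theta\big)=(2\pi)^{-k/2}e^{-c^2/2}\,e^{\mp ts-t^2/2}.$$
In terms of $q$, surface measure on $\{m>0\}$ is $|\mathbb S^{k-2}|(q/\tau)^{k-2}\,dq/m$. The measure $\sigma_c$ on $\{s>0\}$ is $|\mathbb S^{k-2}||\mathbb S^{k-1}|^{-1}(q/c)^{k-2}\,dq/s$. Changing from the first to the second and using (4), we obtain
$$\tau^{k-2}\{R_\ell(\theta,X)-R_\ell(\theta,\delta)\}\ge\int_{s>0,\ q<\tau}(G_+-G_-)\,dN.\tag{9}$$
Here $m=(\tau^2-q^2)^{1/2}$ and
$$G_\pm=\frac sm\int_0^{b(m\pm s)}(m\pm s+t)^n\,e^{\mp ts-t^2/2}\,dt,$$
with $G_-=0$ when $m\le s$. Since $|\mathbb S^{k-1}|\le2|\mathbb S^{k-2}|$, the formula for $\sigma_c$ also gives
$$\sigma_c\{s>0,\ q\le\beta c\}\ge\beta^n/(2n),\qquad 0<\beta\le1.\tag{10}$$

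**Step 2: pairing the two ends of a chord.** Let $m>s$, $r=m-s$ and $\lambda=(m+s)/r$. By Lemma 5, $b(m+s)\ge\lambda^{-K}b(r)$. For $0\le t\le b(r)$ and $h=t/r$, (8) and the inequality $1-\lambda^{-K}\le K(\lambda-1)$ give
$$\frac{\lambda r+\lambda^{-K}t}{r+t}\ge1+(\lambda-1)\frac{1-Kh}{1+h}\ge1+0.96(\lambda-1)\ge\lambda^{0.96}.$$
Substituting $\lambda^{-K}t$ for $t$ in $G_+$ therefore yields
$$G_+\ge\lambda^{0.96n-K}e^{-2sb(r)}G_-\ge\lambda^{0.9D}e^{-2sb(r)}G_-.$$

Call $y$ *exceptional* if $m>s$ and $s\,b(r)>(D/4)\log\lambda$. If $m>s$ and $y$ is not exceptional, then $G_-\le\lambda^{-0.4}G_+$. Also $1-\lambda^{-0.4}\ge0.4(1-1/\lambda)=0.8s/(m+s)$. So the right side of (9) is at least $\mathcal G-\mathcal B$, where
$$\mathcal G=\int_{s>0,\ q<\tau}\frac{0.8s}{m+s}G_+\,dN>0,\qquad \mathcal B=\int_{\text{exceptional}}G_-\,dN.$$
It remains to show $\mathcal B<\mathcal G$, and we may assume that an exceptional point exists.

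At an exceptional point,
$$2A\ge r\,b(r)>\frac D2\,\frac{\log\lambda}{\lambda-1},$$
and the last expression decreases in $\lambda$. This forces $\lambda>119$ when $k\ge6$, and $\lambda>300000$ when $k\le5$. Set $\epsilon=1/60$ and $\epsilon=1/150000$ in these two cases. Since $\lambda+1=2m/r\le2\tau/r$, every exceptional point satisfies
$$r<\epsilon\tau,\qquad \tau\,b(r)>\tfrac D4\log(\tau/r),\qquad (1-\epsilon)\tau\le c\le\tau.\tag{11}$$
The last statement compares the lengths of the plane vectors $(s,q)$ and $(m,q)$.

**Step 3: large spheres carry little weight.** The equation $F(r,b(r))=0$ can be written
$$H(r)=\int H_c(r)\,dN,\qquad H_c(r)=\mathbb E_c\big[s(e^{b(r)s}-1)\pi(re+y)\big],\tag{12}$$
and the integrand defining $H_c$ is nonnegative. Let $r_0$ be the value of $r$ at one exceptional point, and let $\Lambda=\log(\tau/r_0)>4$. For $c>13\tau$, we use (8), (11) and (10) with $\beta=0.8$ to get
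$$H_c(\tau)\le c\,e^{2Ac/\tau}\pi(c-\tau),\qquad H_c(r_0)\ge\frac{0.8^n}{4n}\,c\,e^{0.15D\Lambda c/\tau}\pi(c+\tau).$$
Since $2A\le0.005D\Lambda$ and $K\le1.01D$,
$$\frac{H_c(\tau)}{H_c(r_0)}\le4n\,(1.25)^n(7/6)^A\,e^{-3.5D}\,e^{-K\Lambda}\le\tfrac12(r_0/\tau)^K.$$
By Lemma 5, $(r_0/\tau)^KH(r_0)\le H(\tau)$. So the spheres with $c>13\tau$ contribute at most half of $H(\tau)$.

On the other spheres we use $s(e^{bs}-1)\le bc^2e^{bc}$, and $\mathbb E_c\pi(\tau e+y)\le\pi(\tau)$ by superharmonicity. With $M=\int_{c\le13\tau}c^2\,dN$, this gives
$$H(\tau)\le2e^{26A}\,b(\tau)\,\pi(\tau)\,M.\tag{13}$$

**Step 4: a lower bound for $\mathcal G$.** For $c\le13\tau$ put $w=\max(c,\tau)$, and consider the cap $s>0$, $q\le0.8\min(c,\tau)$. By (10) its probability is at least $(0.8\tau/w)^n/(2n)$. On the cap, $s\ge0.6c$ and $m\ge0.6\tau$. Also $\tau-m=q^2/(\tau+m)\le0.4c$, and likewise $c-s\le0.4\tau$. Hence $w\le m+s\le2w$.

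By (8), $ts+t^2/2\le3A$ in the integral defining $G_+$. By Lemma 5, $(m+s)^nb(m+s)\ge w^{n-K}\tau^Kb(\tau)$. So on the cap,
$$\frac{0.8s}{m+s}G_+\ge0.144\,e^{-3A}\,c^2\,w^{n-K-1}\tau^{K-1}b(\tau).$$
Integrating, and using $(\tau/w)^{K+1}\ge e^{-3A}/169$, we find
$$\mathcal G\ge\frac{0.8^n\,e^{-6A}}{2400\,n}\,\tau^{n-2}\,b(\tau)\,M.\tag{14}$$

**Step 5: an upper bound for $\mathcal B$.** For $0<\rho\le\epsilon\tau$, let $\rho^*$ maximize $b$ over $[\rho,\epsilon\tau]$. At an exceptional point, (8) and $m>s$ give
$$G_-\le(1.02\,r)^n\,\frac{e^{sb(r)}-1}s\le1.02^n\int_0^{\epsilon\tau}n\rho^{n-1}\,\frac{e^{sb(\rho^*)}-1}s\,d\rho.$$
The last integrand is nonnegative for all $s$, so we may integrate it over whole spheres with $(1-\epsilon)\tau\le c\le\tau$.

Both $s^2$ and $\sinh(bs)/s$ increase with $|s|$. Chebyshev's association inequality, with $b=b(\rho^*)$, therefore gives
$$\mathbb E_c\frac{e^{bs}-1}s\le\frac k{c^2}\,\mathbb E_c[s(e^{bs}-1)]\le\frac{k\,e^A\,H_c(\rho^*)}{(1-\epsilon)^2\tau^2\,\pi(\tau)}.$$
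We now use (12), the bound $H(\rho^*)\le(\tau/\rho)^KH(\tau)$, and the inequality $(1-\epsilon)^{-2}n/(n-K)\le2.1$. The result is
$$\mathcal B\le2.1\,k\,(1.02)^n\,e^A\,\epsilon^{D-A}\,\tau^{n-2}H(\tau)/\pi(\tau).$$
Combining this with (13) and (14),
$$\mathcal B/\mathcal G\le10080\,kn\,(1.275)^n\,e^{33A}\,\epsilon^{D-A}.$$
The right side increases with $A$. At the largest permitted $A$, it is below $0.7$ for $k=3$ and below $0.4$ for $k=6$, and it decreases with $k$ within each of the two ranges. So $\mathcal B<\mathcal G$. ∎

### S3 Proof of Theorem 2

The loss will have one jump at a small radius and several jumps just below $|\theta|$. The first yields a bounded gain, while each of the others costs at least a fixed amount.

**Step 1: a scaling limit.** Fix radii $c_0,\dots,c_J\in(0,1)$ and weights $w_0,\dots,w_J>0$. For large $\tau$ take $\theta=\tau e$ and
$$\ell_\tau(t)=\sum_jw_j\,\frac{\tau c_j}{f(\tau c_j)}\,1\{t>\tau c_j\},\qquad\text{so that}\quad N=\sum_jw_j\sigma_{\tau c_j}.$$
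Let $b_\tau$ be the shift in Lemma 4. Pairing $s$ with $-s$ shows that $|b_\tau|$ is at most the Lipschitz constant of $\log\pi$. So every Bayes estimator moves $x$ by a bounded amount along its line through the origin.

Put $\bar F_c(r,b)=\mathbb E_c[se^{bs}|re+y|^{-A}]$. For positive $r\notin\{c_0,\dots,c_J\}$, let $\bar b(r)$ be the zero of $\sum_jw_j\bar F_{c_j}(r,\cdot)$. The convergence in the definition of regular variation is uniform on compact subsets of $(0,\infty)$ (Bingham et al., 1987, Theorem 1.5.2). Hence $F(\tau r,b/\tau)/(\tau\pi(\tau))\to\sum_jw_j\bar F_{c_j}(r,b)$, and $\tau b_\tau(\tau r)\to\bar b(r)$, locally uniformly in such $r$.

Write $r(y)=|e+y|$ and $g(y)=y\cdot(e+y)/r(y)$. Let $\Gamma_j$ be a compact subset of the sphere $|y|=c_j$ on which $r(y)$ avoids $c_0,\dots,c_J$. We can write $X=\tau e+\rho y/c_j$ with $\rho\sim\chi_k$ and $y\sim\sigma_{c_j}$ independent. Uniformly for $y\in\Gamma_j$ and $|\rho-\tau c_j|\le1$, and for every Bayes estimator,
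$$|\delta(X)-\theta|\ge(\delta(X)-\theta)\cdot\frac y{c_j}=\rho-\frac{\bar b(r(y))\,g(y)+o(1)}{\tau c_j}.$$
As $a\to\infty$, we have $\Pr(\rho>a)\sim f(a)/a$, and $\Pr(a+v/a<\rho\le a+1)\sim e^{-v}f(a)/a$ uniformly for bounded $v$. Therefore
$$\liminf_{\tau\to\infty}\{R_{\ell_\tau}(\theta,\delta)-R_{\ell_\tau}(\theta,X)\}\ge\mathcal E:=\sum_{j=0}^Jw_j\Big(\int_{\Gamma_j}e^{-\bar b(r(y))g(y)}\,\sigma_{c_j}(dy)-1\Big).$$
For fixed radii, weights and sets, $\mathcal E$ is continuous in $A$. It is thus enough to achieve $\mathcal E>0$ for each $A\ge k-2$. Continuity at $A=k-2$ then supplies $\kappa_k$, which we take less than $1$.

**Step 2: the large radii.** Constants in the rest of this proof depend only on $k$ and $A$. For $1\le j\le J$ we choose $\epsilon_j,b_j>0$ and set
$$c_j=1-\epsilon_j,\qquad T_j=\log(\epsilon_j^{-K}b_j^{n/2}),\qquad w_j=\eta\,e^{T_j-c_jb_j},$$
where $\eta>0$ is a constant chosen in Step 4. Let $\epsilon_1\le1/8$ be small, and let $b_1=A/(4\epsilon_1)\ge2n$.

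If $A>k-2$, take $J=1$. If $A=k-2$, so that $K=n$, take $J\ge3$ and define $b_{j+1}$ and $\epsilon_{j+1}$ by
$$\Delta_j=\frac{4\log J}{\epsilon_j},\qquad b_{j+1}=b_j+\Delta_j,\qquad T_{j+1}=T_j+(1-\epsilon_j/2)\Delta_j.$$
Then
$$n\log(\epsilon_j/\epsilon_{j+1})=(1-\epsilon_j/2)\Delta_j-\tfrac n2\log(1+\Delta_j/b_j)\ge\Delta_j/2.$$
For small $\epsilon_1$ it follows by induction that $\epsilon_{j+1}\le\epsilon_j/4$ and $\epsilon_{j+1}b_{j+1}\le\epsilon_jb_j\le A/4$. Consequently
$$c_j\Delta_j+\log J\le T_{j+1}-T_j\le c_{j+1}\Delta_j-\log J.$$
Summing these inequalities gives $T_j\ge T_i+c_i(b_j-b_i)+\log J$ for all $i\ne j$. In both cases, then,
$$\sum_{i=1}^Jw_i\,e^{c_ib_j}\le2\eta\,e^{T_j}\qquad(1\le j\le J).\tag{15}$$
Taking $j=1$ shows that $\sum_{i\ge1}w_i\le2w_1$. This tends to zero faster than any power of $\epsilon_1$.

**Step 3: the small radius.** Take $w_0=k/c_0^2$, let $\Gamma_0$ be the whole sphere, and let $c_0\to0$ with everything else fixed. By the divergence theorem, $w_0\bar F_{c_0}(r,b)\to(b-A/r)r^{-A}$, locally uniformly with all derivatives. So, away from $c_1,\dots,c_J$, the function $\bar b$ converges in the same sense to the solution $b_*(r)$ of
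$$(b-A/r)\,r^{-A}+\sum_{i\ge1}w_i\bar F_{c_i}(r,b)=0.\tag{16}$$
On $\Gamma_0$ we have $r(y)=1+s+O(c_0^2)$ and $g(y)=s+c_0^2-s^2+O(c_0^3)$. So the term $j=0$ of $\mathcal E$ tends to
$$\tfrac12b_*(1)^2-n\,b_*(1)-b_*'(1).\tag{17}$$

Consider $\bar F_{c_i}$ and its first derivatives at $r=1$ and $0\le b\le2A$. If $A>k-2$, they are $O(\epsilon_1^{-K})$. If $A=k-2$, they are bounded by a constant. Indeed, $|e+y|^{-A}$ and its derivative in the direction $e$ each have a constant sign on the sphere, and by harmonicity their means are $1$ and $-A$.

In both cases the sum in (16), and its first derivatives, tend to zero there as $\epsilon_1\to0$. Hence $b_*(1)\to A$ and $b_*'(1)\to-A$. So (17) tends to $A^2/2-(k-2)A$, and it exceeds $-k^2/2$ when $\epsilon_1$ is small.

**Step 4: the cost of each large radius.** Let $\epsilon_j\le r\le2\epsilon_j$. On all the large spheres, $|re+y|\ge1/2$. Also $\mathbb E e^{tu}\le Ce^tt^{-n/2}$ for $t>0$. By (15), the sum in (16) at $b=b_j$ is therefore at most $C\eta\,\epsilon_j^{-K}$. The first term of (16) is at most $-2^{-A-2}A\,\epsilon_j^{-K}$. For a small enough constant $\eta$ the total is negative, so $b_*(r)>b_j$.

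Let $\Gamma_j=\{|y|=c_j:\ r(y)\le\epsilon_j(1+1/b_j)\}$. This is a cap around $-c_je$ with angular radius at least $\epsilon_jb_j^{-1/2}$. So its probability is at least $C^{-1}\epsilon_j^nb_j^{-n/2}$. On it,
$$-g(y)=\frac{1-c_j^2-r^2}{2r}\ge\frac{\epsilon_j}r-r\ge c_j-\frac2{b_j}>0.$$
Hence
$$w_j\int_{\Gamma_j}e^{-b_*g}\,d\sigma_{c_j}\ge C^{-1}w_j\,\epsilon_j^nb_j^{-n/2}e^{c_jb_j-2}=\eta'\epsilon_j^{\,k-2-A}$$
for a constant $\eta'>0$. For small $\epsilon_1$ we conclude that
$$\lim_{c_0\to0}\mathcal E\ge\eta'\sum_{j=1}^J\epsilon_j^{\,k-2-A}-1-k^2/2.$$
If $A>k-2$, this is positive when $\epsilon_1$ is small. If $A=k-2$, it is positive when we first choose $J$ large and then $\epsilon_1$ small. Finally, choose $c_0$ small. ∎

### S4 Proof of Theorem 3

The posterior density of $|\theta-x|$ is proportional to the $\chi_p$ density times the spherical mean of $\pi$ around $x$. By (3), that mean is strictly decreasing in the radius. So $B_\alpha(x)$ has posterior probability greater than $1-\alpha$. Since an HPD region has the least volume for its probability, the volume statement follows.

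For coverage, we compare the posterior and sampling distributions of one likelihood ratio statistic. Bickel and Ghosh (1990) and Ghosh and Mukerjee (1993) made such comparisons by asymptotic expansion. Here we need inequalities that hold at all quantiles. Define
$$\psi_R(t)=1-\frac R{(R^2+t^2)^{1/2}},\qquad\text{so that}\quad\psi_R'(t)=\frac{tR}{(R^2+t^2)^{3/2}}.$$

**Lemma 6.** *Let $R^2\ge3p$ and $\eta>0$. Let $T>0$ have density proportional to $t^{p-1}e^{-t^2/2}h(t)$, with $h$ positive and smooth. If $-(\log h)'\ge\eta\psi_R'$, then $T^2+\eta\psi_R(T)$ is stochastically at most $\chi^2_p$. If $-(\log h)'\le\eta\psi_R'/2$, then it is stochastically at least $\chi_p^2$.*

*Proof.* Regard $\psi_R$ as a function $\psi$ of $w=t^2$, with derivatives denoted by dots. The variable $T^2+\eta\psi_R(T)$ is exactly $\chi_p^2$ when $h$ equals
$$h_\eta=(1+\eta\psi/w)^{p/2-1}(1+\eta\dot\psi)\,e^{-\eta\psi/2}.$$
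We have $\psi/w=1/\{R^2+w+R(R^2+w)^{1/2}\}$. Both $\psi/w$ and $\dot\psi$ decrease in $w$, at rates at most $3\dot\psi/R^2$ and $3\dot\psi/(2R^2)$ respectively. Hence $\eta\psi_R'/2\le-(\log h_\eta)'\le\eta\psi_R'$. Under either hypothesis $h/h_\eta$ is monotone, and likelihood ratio order implies stochastic order. ∎

Below, positive constants and $O(\cdot)$ terms depend only on $p,k,A$, and $S$ is large in terms of them. Let $V=-\log\pi$. For a unit vector $u$, write $V_u$ and $V_{uu}$ for its directional derivatives. The function $\langle\cdot\rangle$ is 1-Lipschitz and at least $\sqrt S$, and
$$|\nabla^iV(z)|\le C\langle z\rangle^{-i},\qquad|\nabla^i\pi(z)|\le C\langle z\rangle^{-A-i}\qquad(1\le i\le4).$$
Let $\mathbb E_u$ denote the average over the unit sphere of $\mathbb R^p$. Since $\Pr(|Qu-v|\le\epsilon)\le C\epsilon^{k-1}$ uniformly in $v$,
$$\mathbb E_u\langle z+tu\rangle^{-\gamma}\le Ct^{-\gamma}\qquad\text{for }\gamma\in\{1,A,A+1\}.\tag{18}$$
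Here we used $A+1<k-1$.

For large $S$ the posterior is strongly log-concave, so $C_\alpha(x)$ is convex. The posterior mode $a=a(x)$ solves $x=a+\nabla V(a)$, and $x\mapsto a$ is a diffeomorphism. Define $T\ge0$ by
$$\tfrac12T^2=\tfrac12|\theta-a|^2+V(\theta)-V(a)-\nabla V(a)\cdot(\theta-a).$$
The posterior density is proportional to $e^{-T^2/2}$, so HPD regions are sublevel sets of $T$. Also $T=|\theta-a|(1+O(1/S))$.

**Step 1: the posterior distribution of $T$.** Fix $a$, put $R=\langle a\rangle$, and write $\theta=a+\rho u$. The value $t$ of $T$ satisfies $t^2=\rho^2(1+e_1)$ and $t\,dt=\rho(1+e_2)\,d\rho$, where
$$e_1=2\int_0^1(1-\lambda)V_{uu}(a+\lambda\rho u)\,d\lambda,\qquad e_2=\int_0^1V_{uu}(a+\lambda\rho u)\,d\lambda.$$
Both are $O(1/S)$. So $T$ has a density of the form in Lemma 6, with
$$h(t)=\mathbb E_u\big[(1+e_1)^{1-p/2}(1+e_2)^{-1}\big]=1+O(1/S).$$

For $t\le R/2$, the segment from $a$ to $\theta$ has $\langle\cdot\rangle\ge R/3$. The $i$th derivatives of $e_1$ and $e_2$ in $t$ are then $O(R^{-2-i})$ for $i\le2$. Allowing negative $\rho$ extends $h$ to a smooth even function. Hence $|h'(t)|\le Ct/R^4$.

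For $t\ge R/2$, the bound $|\nabla V|\le C/\sqrt S$ gives $|e_1|+|e_2|\le C/(\rho\sqrt S)$, and so $|\rho-t|\le C/\sqrt S$. Moreover,
$$\partial_\rho e_1=2(e_2-e_1)/\rho,\qquad\partial_\rho e_2=(V_{uu}(\theta)-e_2)/\rho.$$
Since $|V_{uu}(\theta)|\le C/(\sqrt S\langle a+tu\rangle)$, (18) gives $|h'(t)|\le C/(t^2\sqrt S)$.

As $R\ge\sqrt S$, both ranges give $|(\log h)'|\le(C/S)\psi_R'$. By Lemma 6, there is a constant $C_1$ such that the set
$$\{\theta:\ T^2+(C_1/S)\,\psi_{\langle a\rangle}(T)\le\chi^2_{p,1-\alpha}\}\tag{19}$$
has posterior probability at most $1-\alpha$. It is a sublevel set of $T$, so it lies inside $C_\alpha(x)$.

**Step 2: the sampling distribution of $T$.** Now fix $\theta$, put $R=\langle\theta\rangle$, and write $a=\theta+\rho u$. By a change of variables, the density of $a(X)$ is proportional to
$$e^{-T^2/2}\,\pi(a)\,e^{-|\nabla V(a)|^2/2}\det(I+\nabla^2V(a)).$$
Here $t^2=\rho^2(1+e_3)$ and $t\,dt=\rho(1+V_{uu}(a))\,d\rho$, where $e_3=2\int_0^1\lambda V_{uu}(\theta+\lambda\rho u)\,d\lambda$. So $T$ again has a density of the form in Lemma 6. With $z=\theta+tu$, the factor is now $h(t)=\mathbb E_u[\pi(z)e^\xi]$, where
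$$\begin{aligned}\xi={}&V(z)-V(a)-\tfrac12|\nabla V(a)|^2+\log\det(I+\nabla^2V(a))\\&+(1-\tfrac p2)\log(1+e_3)-\log(1+V_{uu}(a)).\end{aligned}$$

Let $h_0(t)=\mathbb E_u\pi(z)$. Its derivative is $t/p$ times the average of $\Delta\pi$ over the ball of radius $t$ around $\theta$. By (3) and (18),
$$-h_0'(t)\ge\frac{A(k-2-A)}p\,t\,(R+t)^{-A-2},\qquad h_0(t)\le C(R+t)^{-A}.\tag{20}$$
We claim that $\xi=O(1/S)$ and
$$|(h-h_0)'(t)|\le(C/S)\,t\,(R+t)^{-A-2}.\tag{21}$$

For $t\le R/2$ and $i\le2$, the $i$th derivative in $t$ of $e_3$ is $O(R^{-2-i})$, and that of $t-\rho$ is $O(R^{-1-i})$. Writing
$$V(z)-V(a)=(t-\rho)\int_0^1V_u(a+\lambda(t-\rho)u)\,d\lambda,$$
we see that $\partial_t^i\xi=O(R^{-2-i})$. So $h-h_0$ extends to an even function with second derivative $O(R^{-A-4})$. This proves the claim in this range.

For $t\ge R/2$ we have $\langle z\rangle\le3t$. As in Step 1, $|e_3|\le C/(\rho\sqrt S)$ and $|\rho-t|\le C/\sqrt S$, so $\langle a\rangle$ and $\langle z\rangle$ are comparable. Moreover,
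$$\partial_\rho e_3=\frac{2(V_{uu}(a)-e_3)}\rho,\qquad\partial_t\rho=\frac{t/\rho}{1+V_{uu}(a)}=1+O\Big(\frac1{\sqrt S\langle z\rangle}\Big).$$
Bounding each term of $\xi$ now gives $|\xi|\le C/(\sqrt S\langle z\rangle)$ and $|\partial_t\xi|\le C/(\sqrt S\langle z\rangle^2)$. By (18),
$$|(h-h_0)'(t)|\le(C/S)\,\mathbb E_u\langle z\rangle^{-A-1}\le(C/S)\,t^{-A-1},$$
which completes the proof of the claim.

For large $S$, (20) and (21) give
$$-(\log h)'(t)\ge\frac{c_1t}{R^2+t^2}\ge c_1\psi_R'(t),$$
where $c_1>0$ does not depend on $S$. By Lemma 6,
$$\Pr\nolimits_\theta\{T^2+c_1\psi_{\langle\theta\rangle}(T)\le\chi^2_{p,1-\alpha}\}\ge1-\alpha.\tag{22}$$

**Step 3: conclusion.** The function $\psi_R(t)$ lies between $t^2/\{2(R^2+t^2)\}$ and $t^2/(R^2+t^2)$. Also $\langle\theta\rangle\le\langle a\rangle+2T$. Hence $\psi_{\langle a\rangle}(T)\le18\,\psi_{\langle\theta\rangle}(T)$. If $S\ge36C_1/c_1$, then by (19) the event
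$$T^2+\tfrac{c_1}2\,\psi_{\langle\theta\rangle}(T)\le\chi^2_{p,1-\alpha}$$
implies $\theta\in C_\alpha(X)$. Since $T$ has a positive density on $(0,\infty)$, this event has strictly greater probability than the event in (22). None of the conditions on $S$ involved $\alpha$ or $\theta$. ∎
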